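\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\g}{\mathfrak g}
\newcommand{\EE}{\mathbb E}
\newcommand{\E}{\mathcal E}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\numberwithin{equation}{section}
\begin{document}
\title{Spectral gaps on pinned path groups of large rank:\\
a dimension-free semi-classical limit and\\ a polynomial bound at every coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a compact simply connected simple Lie group with the Killing
metric. Let $e^\la_2$ be the spectral gap of the Ornstein-Uhlenbeck operator
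on the whole space of paths from the identity to a point $y$, with respect
to the pinned Brownian motion measure of variance $\la^{-1}$.
We show that, for $y$ away from the cut-locus, $e_2^\la/\la$ differs from the
bottom of the Hessian of the energy at the minimal geodesic by
$O(\la^{-1/2})$, with a constant independent of $G$.
We also show that $e^\la_2/\la\ge(\dim G\cdot\max(1,\la))^{-C}$ for all $\la$
and $y$, where $C$ is an absolute constant.
For Brownian loops on $SU(N)$, this gives a Poincar\'e constant which is
independent of $N$ at weak 't~Hooft coupling, and polynomial in $N$
uniformly over all couplings.
\end{abstract}

\section{Introduction}

Let $G$ be a compact, connected, simply connected simple Lie group, and let
$P_y(G)$ be the space of continuous paths $\gamma:[0,1]\to G$ from the
identity $e$ to $y$. Let $\nu^\la_y$ be the pinned Brownian motion measure
with variance parameter $\la^{-1}$. Left multiplication by loops of finite
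energy defines an $H$-derivative $D$. We denote by $-L_\la$ the generator of
the Dirichlet form $\int|DF|^2d\nu_y^\la$ and by $e_2^\la$ its spectral gap.
Since $\nu_y^\la$ is formally proportional to $e^{-\la E(\gamma)}d\gamma$,
where $E$ is the energy, one expects $e^\la_2$ to be governed by the
geodesics when $\la$ is large.

Gross \cite{gross1,gross2} proved a logarithmic Sobolev inequality with a
potential on loop groups and showed that the kernel of $L_\la$ consists of
the constants. This left the problem of whether $e^\la_2>0$.
For the heat kernel measure, Driver and Lohrenz \cite{dl} obtained a
logarithmic Sobolev inequality without potential.
For pinned measures on Riemannian manifolds, where $D$ is defined by the
Levi-Civita connection, Eberle proved local spectral gaps \cite{eberle3} and
found simply connected compact manifolds without a global gap \cite{eberle1}.
Chen, Li and Wu \cite{clw} proved a gap over hyperbolic spaces, and Lin and
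Wu \cite{lw} recently proved a logarithmic Sobolev inequality for loops on a
round sphere, with a constant depending on the dimension and on $\la$.
Aida \cite{aida-small} identified the semi-classical limit of the gap on a
small neighborhood of a minimal geodesic with the bottom of the Hessian of
$E$. He later treated a class of manifolds with a pole \cite{aida-pole}, and
domains of $P_y(G)$ containing finitely many geodesics \cite{aida-group}.

We work on the whole of $P_y(G)$ and ask how the gap depends on the group.
We use the Killing metric. For $G=SU(N)$, fixing $\la$ and letting
$N\to\infty$ is then the 't~Hooft limit. The measure $\nu^\la_e$ describes
the holonomies of the Yang-Mills field on a sphere along a family of nested
simple loops, and it undergoes the Douglas-Kazakov transition at
$\la^{-1}=2\pi^2$ \cite{dk,dn}. Functional inequalities uniform in $N$ are
known for lattice gauge theories at strong coupling, where the Bakry-\'Emery
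criterion applies \cite{szz}. In our problem $E$ has infinitely many saddle
points and its Hessian is not bounded below. Moreover, the nearest saddle is
at distance of order $\sqrt N$ from the constant loop, whereas a typical
loop is at distance of order $N$. Thus localization to small metric
neighborhoods of the geodesics is not available.

We prove two results. First, the semi-classical limit of \cite{aida-small}
holds on the whole space, with an error term independent of $G$. Second, the
gap is bounded below by an inverse power of $\dim G$ for every $\la$ and $y$.
In particular, relaxation is never exponentially slow in the rank, on either
side of the transition or at the transition.

Both proofs use the fact that root spaces have real dimension two, which is
also the reason why geodesics in $G$ have even index \cite{bott}.
For the first result we measure velocities in the operator norm of the
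adjoint representation and find two unstable directions by observing the
velocity through a Gaussian noise. Such observations are familiar from
stochastic localization \cite{eldan,em}. For the second we follow the
gradient of a martingale, in the spirit of \cite{chl,bbd}. There the
multiplicity two exactly compensates the failure of log-concavity of the heat
kernel in the radial directions.

Section 2 contains the statements and the known facts which we use.
The dimension-free estimates are proved in Section 3.
Section 4 treats the finite dimensional distributions, and
Section 5 combines the two to prove the theorems.

\section{Statement of results}

Let $\g$ be the Lie algebra of $G$ and $d=\dim G$. We set
$(X,Y)=-\tr(\ad X\ad Y)$ and $|X|=(X,X)^{1/2}$. Then ${\rm Ric}=\frac14$,
and $\sum_a|[e_a,X]|^2=|X|^2$ for an orthonormal basis $\{e_a\}$.
We also use the $\Ad$-invariant norm
$$
\|X\|=\|\ad X\|_{op},\qquad \|X\|\le|X|\le\sqrt d\,\|X\|.
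$$
Tangent vectors are identified with elements of $\g$ by right translation.
Let $p_t$ be the convolution kernel of $e^{t\Delta/2}$ with respect to the
normalized Haar measure. We write $\ep=1/\la$. The measure $\nu_y^\la$ is
the law of the bridge from $e$ to $y$ with transition density $p_{\ep t}$,
and $\EE$ denotes its expectation.

Let $H_0=H^1_0([0,1],\g)$ with $|h|^2=\int_0^1|\dot h|^2dt$.
For a smooth cylindrical function $F$, define $DF\in H_0$ by
$(DF,h)=D_hF=\frac{d}{ds}F(e^{sh}\gamma)|_{s=0}$. This is the derivative
used in \cite{gross1,aida-group}. We put
$$
\E(F)=\ep\,\EE|DF|^2,\qquad \E_1(F)=\E(F)+\EE F^2,\qquad
\frac{e_2^\la}{\la}=\inf_{F\ \text{non-constant}}\frac{\E(F)}{\Var F}.
$$
Finally, let
$$
\rho(y)=\min\{\|X\|:e^X=y\}\in[0,2\pi],\qquad e_0(y)=1-\frac{\rho(y)}{2\pi}.
$$
A minimal geodesic $e^{tX}$ from $e$ to $y$ has $\|X\|=\rho(y)$, and the
Hessian of $E$ there is $|h|^2-(X,\int_0^1[h,\dot h]dt)$. The bottom of its
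spectrum is $e_0(y)$; see \cite{aida-group}. This number vanishes exactly on
the cut-locus of $e$.

\emph{Throughout the paper, $C$ denotes an absolute constant.} It may change
from line to line but never depends on $G$, $y$ or $\la$.

\begin{thm}\label{main1}
$(1)$ For all $G$, $y$ and $\la$,
$$
\frac{e_2^\la}{\la}\ge e_0(y)-\frac{C}{\sqrt\la}.
$$
$(2)$ For $\delta>0$ there is a constant $C_\delta$, depending only on
$\delta$, such that $e_0(y)\ge\delta$ and $\la\ge C_\delta$ imply
$$
\frac{e_2^\la}{\la}\le e_0(y)+\frac{C_\delta}{\sqrt\la}.
$$
\end{thm}

\begin{thm}\label{main2}
For all $G$, $y$ and $\la$,
$$
\frac{e_2^\la}{\la}\ge\bigl(d\max(1,\la)\bigr)^{-C}.
$$
On the loop group, that is for $y=e$, we have $e_2^\la/\la\ge d^{-C}$ for
all $\la>0$.
\end{thm}

For general end points, a power of $d$ is necessary in Theorem~\ref{main2}.

\begin{pro}\label{example}
Let $G=SU(N)$ and $y={\rm diag}(-1,-1,1,\dots,1)$. Then $e_2^\la\le C/N$
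for all $\la\ge C$.
\end{pro}

\begin{rem}
By tensorization, both theorems extend to all compact simply connected Lie
groups with the Killing metric. We have not optimized the exponent in
Theorem~$\ref{main2}$. We do not know whether $d^{-C}$ can be replaced by an
absolute constant when $y=e$; Theorem~$\ref{main1}$ gives this for
$\la\ge C$. We make no claim about the different Dirichlet form defined by
the Levi-Civita connection of $G$.
\end{rem}

We now recall the calculus on $P_y(G)$ \cite{gross1,gross2,mm}. Let
$$
b(t)=\int_0^t\circ d\gamma\,\gamma^{-1},\qquad
\beta(h)=\int_0^1(\dot h,db),\qquad \xi=b(1),\qquad
\kappa=\frac{\|\xi\|}{2\pi}.
$$
We call $\xi$ the velocity. Under $\nu^\la_y$, $b$ is a Brownian motion of
variance $\ep$ plus a process whose total variation has all moments. We have
\begin{equation}\label{ibp}
D_hb(t)=h(t)+\int_0^t[h,db],\qquad \EE[F\beta(h)]=\ep\,\EE[D_hF].
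\end{equation}
Here $F$ may be any smooth function of finitely many values of $\gamma$ and
integrals $\int(k,db)$, with derivatives of polynomial growth. The integrands
$k$ below are deterministic and piecewise smooth. For a finite sum
$V=\sum v_ih_i$ with such coefficients, set
$D^*V=\sum(v_i\beta(h_i)-\ep D_{h_i}v_i)$. Then
$\EE[FD^*V]=\ep\,\EE[D_VF]$.

For $n\ge2$ let $\mathcal S_n=\sigma(\gamma(i/n):0<i<n)$, and let
$\mathcal C_n$ be the space of smooth functions of these variables. Put
$$
\tau=\frac\ep n,\qquad
g_i=\gamma(\tfrac in)\gamma(\tfrac{i-1}n)^{-1},\qquad
b_i=b(\tfrac in)-b(\tfrac{i-1}n).
$$
Given $\mathcal S_n$, the $n$ pieces of the path are, after right translation
and rescaling of time, independent bridges of variance $\tau$ from $e$ to
$g_i$. By the Cameron-Martin formula,
$\EE e^{(X,\xi)}=e^{\ep|X|^2/2}p_\ep(e^{-\ep X}y)/p_\ep(y)$. Hence
\begin{equation}\label{cov}
\EE\xi=-\ep\nabla\log p_\ep(y),\qquad
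\Cov(b_i\,|\,\mathcal S_n)=\tau I+\tau^2\nabla^2\log p_\tau(g_i).
\end{equation}

Extend a path by $\gamma(t+1)=\gamma(t)y$ and, for rational $r$, let
$(\Theta_r\gamma)(t)=\gamma(r)^{-1}\gamma(t+r)$. On any uniform grid
containing $r$, this map permutes the left increments cyclically and
conjugates some of them by $y$. Since $p_t$ is central, $\Theta_r$ preserves
$\nu_y^\la$. It carries the direction $h$, extended periodically, to
$\Ad(\gamma(r)^{-1})(h(\cdot+r)-h(r))$. So it preserves $\E$, and it shifts
the function $t\mapsto|\frac d{dt}DF(t)|$ by $r$.

Apart from the structure theory of compact groups \cite{helgason1,helgason2},
we use the following results.

\begin{thm}\label{known}
$(1)$ {\rm (Malliavin-Stroock \cite{ms})} For fixed $G$, as $t\to0$,
$t\nabla^2\log p_t\to-\frac12\nabla^2{\rm dist}(e,\cdot)^2$ uniformly on
compact sets disjoint from the cut-locus of $e$.

\noindent
$(2)$ {\rm (Brascamp-Lieb \cite{bl})} The Dirichlet heat semigroup of a
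bounded convex Euclidean domain $\Omega$ preserves log-concavity.

\noindent
$(3)$ {\rm (Hardy's inequality, see \cite{mmp})} For such $\Omega$ and
$v\in H^1_0(\Omega)$,
$\int v^2\,{\rm dist}(\cdot,\partial\Omega)^{-2}\le4\int|\nabla v|^2$.
\end{thm}

\section{Estimates of the velocity and the Bochner inequality}

Fix a maximal torus with Lie algebra $\mathfrak t$, and a system of positive
roots. The eigenvalues of $\ad\theta$, $\theta\in\mathfrak t$, are $0$ and
$\pm\sqrt{-1}\alpha(\theta)$. Let
$$
\mathfrak A=\{\theta\in\mathfrak t: 0\le\alpha(\theta)\le2\pi
\text{ for all }\alpha>0\}
$$
be the Weyl alcove. Since $G$ is simply connected, each $x\in G$ is conjugate
to $e^{\theta(x)}$ for a unique $\theta(x)\in\mathfrak A$. The letter $Z$
denotes a standard Gaussian vector in $\g$.

\begin{lem}\label{rho}
$(1)$ We have $\rho(x)=\|\theta(x)\|$. The function
$\rho(x,x')=\rho(xx'^{-1})$ is a bi-invariant distance, and
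$$
\|\theta(x)-\theta(x')\|\le\rho(x,x'),\qquad \rho(e^X,e^Y)\le\|X-Y\|.
$$
$(2)$ $\rho(e^X)\ge\min(\|X\|,4\pi-\|X\|)$.

\noindent
$(3)$ $\EE\|Z\|^2\le C$.

\noindent
$(4)$ The function $\rho_s=e^{s\Delta/2}\rho$ satisfies
$|(\nabla\rho_s,X)|\le\|X\|$, $|\Delta\rho_s|\le C/\sqrt s$ and
$|\rho_s-\rho|\le C\sqrt s$.
\end{lem}

\begin{proof}
(1) At a regular point $ke^\theta k^{-1}$, the derivative of $\theta$ in the
direction $X$ is the projection of $\Ad(k^{-1})X$ to $\mathfrak t$. This
projection is an average over the torus, so it contracts $\|\cdot\|$. The
singular set has codimension three and $\theta$ is continuous. Hence
$\|\theta(x)-\theta(x')\|$ is at most the $\|\cdot\|$-length of any smooth
curve from $x'$ to $x$. Taking $x'=e$, we see that $\|\theta(x)\|$ and
$\rho(x)$ both equal the length distance from $e$ to $x$. The last assertion
holds because the differential of $\exp$ at $X$ is $\int_0^1e^{t\ad X}dt$.

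(2) If $\|X\|\le2\pi$, then $X$ is conjugate to a point of $\mathfrak A$, and
$\rho(e^X)=\|X\|$. Otherwise we may assume $X\in\mathfrak t$ and write
$X=\theta'+\ell$, where $\theta'$ is a Weyl conjugate of $\theta(e^X)$,
$e^\ell=e$ and $\ell\ne0$. The number $\|\ell\|$ is a multiple of $2\pi$, and
it exceeds $2\pi$ by the first case. Thus $4\pi\le\|X\|+\rho(e^X)$.

(3) The five exceptional algebras may be ignored. A classical algebra is
contained in some $\mathfrak u(m)$ with $|X|^2=c\tr XX^*$ and $c\ge m/3$.
Then $\sqrt c\,Z$ is a conditional expectation of a standard Gaussian element
of $\mathfrak u(m)$, whose squared operator norm has mean at most $Cm$.
Use Jensen's inequality and $\|Z\|\le2\|Z\|_{op}$.

(4) The first bound follows from (1). Integrating by parts,
$$
|\Delta\rho_s(x)|=\Bigl|\int(\nabla p_s(z),\nabla\rho(zx))\,dz\Bigr|
\le\int\|\nabla p_s(z)\|\,dz .
$$
By (\ref{cov}), $-s\nabla\log p_s$ is the conditional expectation, given the
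end point of the free Brownian motion, of a vector distributed as $\sqrt sZ$.
So the last integral is at most $\EE\|Z\|/\sqrt s$. Integration in $s$ gives
the third bound.
\end{proof}

In the next four statements $f$ is an arbitrary smooth cylindrical function.
By approximation they also hold for Lipschitz cylindrical functions.

\begin{lem}\label{modes}
Let $c\in H^1_0([0,1],\mathbb R)$ be piecewise smooth with
$\int\dot c^2\le1$, and let $B=\int_0^1\dot c\,db$. Then
$\EE[\|B\|^2f^2]\le C\ep\,\E_1(f)$. This applies in particular to
$B=b(t)-t\xi$.
\end{lem}

\begin{proof}
The function $\Phi(z)=\EE\|z+\sqrt\ep Z\|^2$ is smooth and convex. Convexity,
Gaussian integration by parts and Lemma~\ref{rho}(3) give
$$
(\nabla\Phi(z),z)\ge\|z\|^2-C\ep,\qquad
|\nabla\Phi(z)|+\sqrt\ep\,|\Delta\Phi(z)|\le C(\|z\|+\sqrt\ep).
$$
Let $V(t)=c(t)\nabla\Phi(B)$. By (\ref{ibp}),
$D_{ce_a}B=(\int\dot c^2)e_a+[e_a,\int c\dot c\,db]$. The product of a
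symmetric and a skew-symmetric matrix has trace zero, so
$$
D^*V=(\nabla\Phi(B),B)-\ep\Bigl(\int\dot c^2\Bigr)\Delta\Phi(B).
$$
The identity $\EE[f^2D^*V]=2\ep\,\EE[fD_Vf]$ therefore gives
$$
\EE[\|B\|^2f^2]\le C\sqrt\ep\,
\EE\bigl[(\|B\|+\sqrt\ep)\,|f|\,(|f|+\sqrt\ep|Df|)\bigr].
$$
The Schwarz inequality completes the proof.
\end{proof}

The next lemma expresses the instability of paths with $\kappa>1$. The
factor $2$ in its second part is essential.

\begin{lem}\label{unstable}
$(1)$ For all $\ep$, $\EE[\kappa f^2]\le C(1+\ep)\E_1(f)$.

\noindent
$(2)$ For $\ep\le1$, $2\,\EE[(\kappa-1)_+f^2]\le\E(f)+C\sqrt\ep\,\E_1(f)$.
\end{lem}

\begin{proof}
Let $g$ be Haar distributed and independent of $\gamma$. Put
$\tilde\gamma=g\gamma$, $\tilde b=\Ad(g)b$ and $\tilde\xi=\Ad(g)\xi$. For a
smooth \emph{periodic} $h$, let $\partial_h$ be the derivative along
$e^{sh}\tilde\gamma$. It is the sum of a translation of $g$ and of $D_k$,
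where $k=\Ad(g^{-1})(h-h(0))$. Thus $\partial_hf=D_kf$, and (\ref{ibp}) gives
$$
\partial_h\,d\tilde b=dh+[h,d\tilde b],\qquad
\EE[F\tilde\beta(h)]=\ep\,\EE[\partial_hF],\qquad
\tilde\beta(h)=\int_0^1(\dot h,d\tilde b).
$$

Fix $s>0$ and $\eta\in\g$, and set
$$
Z=(\eta-\tilde\xi)/s,\qquad q=(2\pi s^2)^{-d/2}e^{-|Z|^2/2}.
$$
The adjoint of $\partial_h$ for the weight $q$ is $-\partial_h+U$, with
$U=\ep^{-1}\tilde\beta(h)-\partial_h\log q$. Expanding
$\EE[(\partial_hf-Uf)^2q]\ge0$ and integrating by parts, we get
\begin{equation}\label{comm}
\EE[(\partial_hf)^2q]\ge-\EE[(\partial_hU)f^2q],
\end{equation}
where
$$
\ep\,\partial_hU=\partial_h\tilde\beta(h)
+\frac\ep{s^2}|\partial_h\tilde\xi|^2-\frac\ep s(Z,\partial_h^2\tilde\xi).
$$

Choose orthonormal $X,X'\in\g$ with $([X,X'],\eta)=\|\eta\|$, and take
\begin{equation}\label{circle}
h(t)=\frac1{2\pi}\bigl(\cos(2\pi t)X+\sin(2\pi t)X'\bigr).
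\end{equation}
Then $|\dot h|=1$, and $[h,\dot h]=[X,X']/2\pi$ is constant. Hence
$$
\partial_h\tilde\beta(h)=1-\frac{([X,X'],\tilde\xi)}{2\pi}
\le1-\frac{\|\eta\|-s\|Z\|}{2\pi}.
$$
Let $M$ be the sum of the four numbers $\|\int\cos(2\pi jt)\,db\|$ and
$\|\int\sin(2\pi jt)\,db\|$, $j=1,2$. We have
$$
\partial_h\tilde\xi=\int[h,d\tilde b],\qquad
\partial_h^2\tilde\xi=\int[h,\dot h]\,dt+\int[h,[h,d\tilde b]].
$$
For unit vectors $Y,Y'$ and any $B\in\g$,
$|(Z,[Y,[Y',B]])|=|([Z,Y],[Y',B])|\le\|Z\|\|B\|$. Therefore
$$
|\partial_h\tilde\xi|\le M,\qquad
|(Z,\partial_h^2\tilde\xi)|\le C\|Z\|(1+\kappa+M).
$$
The same estimates hold for $h(\cdot+\frac14)$, whose derivative is
orthogonal to $\dot h$. Adding (\ref{comm}) for these two directions, we get
$$
\ep\,\EE[|Df|^2q]\ge
\EE\Bigl[\Bigl\{2\Bigl(\frac{\|\eta\|}{2\pi}-1\Bigr)
-C\Bigl(s\|Z\|+\frac{\ep M^2}{s^2}+\frac\ep s\|Z\|(1+\kappa+M)\Bigr)
\Bigr\}f^2q\Bigr].
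$$
Integrate this over $\{\|\eta\|>2\pi\}$, and extend the integrals of the left
side and of the error terms to all $\eta$. Under $q\,d\eta$, the vector $Z$
is standard Gaussian and independent of $(g,\gamma)$. Since
$\|\eta\|\ge\|\xi\|-s\|Z\|$, we obtain
$$
2\,\EE[(\kappa-1)_+f^2]\le\E(f)
+C\,\EE\Bigl[\Bigl(s+\frac{\ep M^2}{s^2}+\frac\ep s(1+\kappa+M)\Bigr)f^2\Bigr].
$$
Lemma~\ref{modes} bounds the terms containing $M$. If $s$ is a large absolute
multiple of $1+\ep$, the term containing $\kappa$ is absorbed by the left
side, and (1) follows. Taking $s=\sqrt\ep$ and using (1) gives (2).
\end{proof}

\begin{lem}\label{follow}
$(1)$ For $\ep\le1$ and $0\le t\le1$,
$\EE[\rho(\gamma(t),e^{t\xi})f^2]\le C\sqrt\ep\,\E_1(f)$.

\noindent
$(2)$ For all $\ep$, $n$ and $i$,
$\EE[\sqrt n\,\rho(g_i)f^2]\le C(1+\ep)\E_1(f)$.
\end{lem}

\begin{proof}
Let $\phi_u(x)$ be smooth on $[0,t]\times G$, and put
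$Y_u=\nabla\phi_u(\gamma(u))$. Define $V\in H_0$ by
$\dot V=Y1_{[0,t]}-\int_0^tY_u\,du$. We claim that, for bounded $F$ as in
(\ref{ibp}),
\begin{align}\label{ito}
\EE\bigl[F\{\phi_t(\gamma(t))-\phi_0(e)\}\bigr]
&=\ep\,\EE[(DF,V)]\nonumber\\
&\quad+\EE\Bigl[F\int_0^t\bigl\{\partial_u\phi_u+(\nabla\phi_u,\xi)
+\ep(\tfrac12-u)\Delta\phi_u\bigr\}(\gamma(u))\,du\Bigr].
\end{align}
Indeed, if $c(0)=0$ and $\dot c=1_{[u,u']}-(u'-u)$, then $c(u)=-u(u'-u)$, and
$$
D^*(cY_u)=\bigl(Y_u,\,b(u')-b(u)-(u'-u)\xi\bigr)
+\ep u(u'-u)\Delta\phi_u(\gamma(u)).
$$
Sum over a partition of $[0,t]$ and let the mesh tend to zero. The vector
fields converge boundedly to $V$. Their images under $D^*$ converge in $L^1$
to
$$
\int_0^t(Y_u,db(u)-\xi\,du)+\ep\int_0^tu\,\Delta\phi_u(\gamma(u))\,du,
$$
where the first term is an It\^o integral. It\^o's formula now gives
(\ref{ito}).

(1) For $\eta\in\g$ take $\phi_u(x)=\rho_\ep(e^{-u\eta}x)$ and $F=f^2q$, where
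$Z=(\eta-\xi)/\sqrt\ep$ and $q=(2\pi\ep)^{-d/2}e^{-|Z|^2/2}$. Since
$\partial_u\phi_u=-(\nabla\phi_u,\eta)$, Lemma~\ref{rho}(4) bounds the last
integrand in (\ref{ito}) by $\sqrt\ep(\|Z\|+C)$. We also have $|V|\le1$,
$|(\dot V(u),X)|\le2\|X\|$ and $D_V\xi=-\int_0^1[\dot V,b]\,du$. Hence
$$
\ep|D_V\log q|=\sqrt\ep\,|(Z,D_V\xi)|\le4\sqrt\ep\,\|Z\|\int_0^1\|b(u)\|\,du.
$$
Finally,
$\phi_t(\gamma(t))-\phi_0(e)\ge\rho(\gamma(t),e^{t\xi})-\sqrt\ep(\|Z\|+C)$.
Integrate (\ref{ito}) in $\eta$. The assertion follows, because
$\EE[\|b(u)\|f^2]\le C\E_1(f)$ by Lemmas~\ref{modes} and \ref{unstable}(1).

(2) Using $\Theta_r$, we may assume $i=1$. Take $t=1/n$, $\phi_u=\rho_t$ for
all $u$, and $F=f^2$. Then $|V|\le\sqrt t$, and the assertion follows from
(\ref{ito}), Lemma~\ref{rho}(4) and Lemma~\ref{unstable}(1).
\end{proof}

\begin{pro}\label{key}
There is an absolute constant $\ep_0>0$ such that, for $\ep\le\ep_0$,
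$$
\EE[\kappa f^2]\le\E(f)+\Bigl(\frac{\rho(y)}{2\pi}+C\sqrt\ep\Bigr)\EE f^2.
$$
\end{pro}

\begin{proof}
We have $\kappa=2(\kappa-1)_++\min(\kappa,2-\kappa)$. By Lemma~\ref{rho},
$$
2\pi\min(\kappa,2-\kappa)\le\rho(e^\xi)\le\rho(y)+\rho(y,e^\xi).
$$
So Lemma~\ref{unstable}(2) and Lemma~\ref{follow}(1) with $t=1$ give
$$
\EE[\kappa f^2]\le(1+C_1\sqrt\ep)\E(f)
+\Bigl(\frac{\rho(y)}{2\pi}+C_1\sqrt\ep\Bigr)\EE f^2
$$
with $C_1$ absolute. For small $\ep$, Lemma~\ref{unstable}(2) also gives
$\EE[\kappa f^2]\le\frac34\E(f)+2\,\EE f^2$. Average these two inequalities
with the weights $1-4C_1\sqrt\ep$ and $4C_1\sqrt\ep$.
\end{proof}

We insert this estimate into the Bochner formula. Versions of that formula
are in \cite{getzler,ff,aida-vanishing}, and the connection $\Gamma$ below
is the one in \cite{dl}. We derive the form which we need.

\begin{pro}\label{bochner}
For $\ep\le\ep_0$ and $F\in\mathcal C_n$,
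$\EE(D^*DF)^2\ge(e_0(y)-C\sqrt\ep)\,\E(F)$.
\end{pro}

\begin{proof}
For $h,k\in H_0$ set
$$
a(h,k)=\int_0^1[h,\dot k]\,du,\qquad
(\Gamma_hk)(t)=\int_0^t[h,\dot k]\,du-t\,a(h,k).
$$
The operator $\Gamma_h$ is skew-symmetric, and we have
$\Gamma_hk-\Gamma_kh=[h,k]$ and $[D_h,D_k]=-D_{[h,k]}$. By (\ref{ibp}),
\begin{equation}\label{Dbeta}
D_h\beta(k)=(h,k)-(\xi,a(h,k))-\beta(\Gamma_hk).
\end{equation}
Let $\{h_i\}$ be an orthonormal basis of the elements of $H_0$ which are
linear between consecutive points of $\frac1n\mathbb Z$. Write $D_i$,
$\Gamma_i$ for $D_{h_i}$, $\Gamma_{h_i}$, and put
$$
V=DF=\sum v_ih_i,\qquad Q_{ij}=D_iv_j,\qquad T_{ij}=(\Gamma_iV,h_j).
$$
The matrix $S=Q-T$ is symmetric by the commutation relation. Two integrations
by parts give
$$
\EE(D^*V)^2=\ep\,\EE\sum v_iv_jD_j\beta(h_i)
+\ep^2\,\EE\Bigl[\tr Q^2+\sum v_j[D_i,D_j]v_i\Bigr].
$$
Put $R=\sum_iD_{\Gamma_Vh_i}v_i$, and note that
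$\sum_iD_{\Gamma_iV}v_i=\tr TQ$. Then
$$
\sum v_j[D_i,D_j]v_i=R-\tr TQ,\qquad
\EE\sum v_iv_j\beta(\Gamma_jh_i)=\ep\,\EE[R+\tr TQ].
$$
When we substitute (\ref{Dbeta}), the terms $R$ cancel, and
$$
\EE(D^*V)^2=\ep\,\EE\bigl[|V|^2-(\xi,a(V,V))\bigr]
+\ep^2\,\EE\bigl[\tr S^2-\tr T^2\bigr].
$$
Wirtinger's inequality gives $(\xi,a(V,V))\le\kappa|V|^2$. Also
$$
\tr T^2\le\sum_i\int_0^1|[h_i,\dot V]|^2dt
\le\int_0^1t(1-t)|\dot V|^2dt\le\tfrac14|V|^2 .
$$
Let $f=(|V|^2+\vartheta)^{1/2}$ with $\vartheta>0$. Since $(\Gamma_iV,V)=0$,
we have $fD_if=\sum_jS_{ij}v_j$, and thus $|Df|^2\le\tr S^2$. Apply
Proposition~\ref{key} to $f$ and let $\vartheta\to0$.
\end{proof}

\section{Finite dimensional distributions and the Weyl alcove}

By (\ref{cov}) and Lemma~\ref{unstable}(1) with $f=1$, we have the first of
the estimates
\begin{equation}\label{heat}
|\nabla\log p_t|\le C\sqrt d\,(1+t^{-1}),\qquad
\|\nabla^2\log p_t\|_{op}\le Cd\,(1+t^{-1})^2 .
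\end{equation}
The second follows from the first by differentiating
$$
p_t(e^{(r+r')X}x)=\int p_{t/2}(e^{rX}z)\,p_{t/2}(z^{-1}e^{r'X}x)\,dz
$$
once in $r$ and once in $r'$.

From now on, \emph{$P$ denotes a quantity bounded by
$(dn(\ep+\ep^{-1}))^C$}. We give $G^{n-1}$ the product metric.

\begin{pro}\label{finite}
For all $n\ge2$, $\ep$, $y$ and $f\in\mathcal C_n$, we have
$\Var f\le P\,\EE|\nabla f|^2$.
\end{pro}

The proof rests on the following lemma. Let $K_X(x)=X-\Ad(x)X$ be the vector
field which generates conjugation. For $u\in C^\infty(G)$ set
$$
\Psi(u)^2=\sum_a(K_{e_a}u)^2+\sum_{a,a'}(K_{e_a}K_{e_{a'}}u)^2 .
$$
Let $W_r=\{x:{\rm dist}(\theta(x),\partial\mathfrak A)<r\}$. The notation
$|\nabla^2u|$ stands for the Hilbert-Schmidt norm.

\begin{lem}\label{alcove}
$(1)$ Suppose that $\|\nabla^2\log p_t\|_{op}\le A$ and $0<\zeta<1$. Outside
$W_r$,
\begin{align*}
2\nabla^2\log p_t(\nabla u,\nabla u)
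&\le(1-\zeta)|\nabla^2u|^2+\bigl(\tfrac14+4\zeta A\bigr)|\nabla u|^2\\
&\quad+C\Bigl(\frac{d^2}{\zeta r^4}+\frac{dA}{r^2}\Bigr)\Psi(u)^2 .
\end{align*}
$(2)$ For Lipschitz $v$ on $G$,
$\int_{W_r}v^2dx\le4r^2\int_G(|\nabla v|^2+d\,v^2)\,dx$.
\end{lem}

\begin{proof}
Put $\sigma_\alpha=2\sin(\alpha(\theta)/2)$ and
$J(\theta)=\prod_{\alpha>0}\sigma_\alpha$. The Weyl integration formula has
density proportional to $J^2$. The Laplacian acts on central functions as
$J^{-1}(\Delta_{\mathfrak t}+d/24)J$, and $\Delta_{\mathfrak t}J=-(d/24)J$.

For (2), fix $k\in G$ and let $v_k(\theta)=v(ke^\theta k^{-1})$. Then $v_kJ$
vanishes on $\partial\mathfrak A$, and
$$
\int_{\mathfrak A}|\nabla(v_kJ)|^2
=\int_{\mathfrak A}\Bigl(|\nabla v_k|^2+\frac d{24}v_k^2\Bigr)J^2 .
$$
Apply Theorem~\ref{known}(3) and integrate in $k$.

We turn to (1). The function $J1_{\{|\theta|<s\}}$ is log-concave on
$\mathfrak A$. Apply Theorem~\ref{known}(2) to it, normalize, and let
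$s\to0$. This shows that $Jp_t$ is log-concave on $\mathfrak A$.

By conjugation we may work at a point $x=e^\theta\notin W_r$. Let $z$ be the
component of $\nabla u(x)$ in $\mathfrak t$, and put
$w_\alpha=\frac12\cot(\alpha(\theta)/2)\,\alpha(z)$. The torus is totally
geodesic and $\sum_{\alpha>0}\alpha(z)^2=|z|^2/2$. So log-concavity gives
\begin{equation}\label{radial}
2\nabla^2\log p_t(z,z)\le-2\nabla_{\mathfrak t}^2\log J(z,z)
=2\sum_{\alpha>0}\frac{\alpha(z)^2}{\sigma_\alpha^2}
=2\sum_{\alpha>0}w_\alpha^2+\frac14|z|^2 .
\end{equation}

Let $X$ be a unit vector in the real root plane of $\alpha$. Then
$K_X(x)=\sigma_\alpha\hat X$, where $X\mapsto\hat X$ is a rotation of this
plane. The acceleration of the curve $e^{sX}xe^{-sX}$ at $s=0$ is
$-[X,\Ad(x)X]=-\sin\alpha(\theta)\,H_\alpha$, where $(H_\alpha,\cdot)=\alpha$.
Therefore
\begin{equation}\label{angular}
(\nabla u,\hat X)=\sigma_\alpha^{-1}K_Xu,\qquad
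\nabla^2u(\hat X,\hat X)=w_\alpha+\sigma_\alpha^{-2}K_X^2u .
\end{equation}
Let $\sigma=\min_\alpha\sigma_\alpha$. Each root plane supplies two
orthonormal vectors in (\ref{angular}). Hence
$$
\Bigl(2\sum_{\alpha>0}w_\alpha^2\Bigr)^{1/2}\le|\nabla^2u|+\sigma^{-2}\Psi(u).
$$
The form $\nabla^2\log p_t(x)$ is invariant under the torus, so it has no
mixed terms between $\mathfrak t$ and $\mathfrak t^\perp$. By (\ref{radial})
and (\ref{angular}), the left side of (1) is thus at most
$$
\frac{|\nabla^2u|^2}{1-\zeta}+\frac14|\nabla u|^2
+\Bigl(\frac1{\zeta\sigma^4}+\frac{2A}{\sigma^2}\Bigr)\Psi(u)^2 .
$$
It is also at most $2A|\nabla u|^2$. Average these two bounds with the
weights $(1-\zeta)^2$ and $1-(1-\zeta)^2\le2\zeta$.

It remains to bound $\sigma$ below. The Cartan integers are at most $3$ in
absolute value, so $|\alpha^\vee|^2\le9d$ and $|H_\alpha|\ge2/(3\sqrt d)$. The
point $\theta$ is at distance at least $r$ from the hyperplanes $\alpha=0$ and
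$\alpha=2\pi$. Hence $\sigma\ge r/(C\sqrt d)$.
\end{proof}

\begin{proof}[Proof of Proposition~$\ref{finite}$]
The law of $(\gamma(i/n))_{0<i<n}$ has a smooth positive density. By
(\ref{heat}), the Hessian of its logarithm is bounded by $P$. It suffices to
consider a first non-constant eigenfunction $f$ of the form $\EE|\nabla f|^2$,
and we may assume that its eigenvalue is at most $1$. Put
$I_*=\EE|\nabla f|^2$. The integrated Bochner formula on $G^{n-1}$ gives
\begin{equation}\label{second}
\EE|\nabla^2f|^2\le PI_* .
\end{equation}

Let $x_t=\gamma(t/\ep)y^{-1}$ for $0\le t\le\ep$. This is a bridge ending at
$e$, with generator $\frac12\Delta+\nabla\log p_{\ep-t}\cdot\nabla$. Regard
$f$ as a function of $x_\tau,\dots,x_{(n-1)\tau}$. For $j\tau<t<(j+1)\tau$ and
$0\le j\le n-2$, put
$$
u_t(x)=\EE[f\,|\,x_\tau,\dots,x_{j\tau},\ x_t=x],\qquad
I(t)=\EE|\nabla u_t(x_t)|^2 .
$$
It\^o's formula and the Bochner formula give $\Var f=\int_0^{\ep-\tau}I(t)\,dt$
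and
\begin{equation}\label{Iprime}
I'(t)=\EE\Bigl[|\nabla^2u_t|^2+\tfrac14|\nabla u_t|^2
-2\nabla^2\log p_{\ep-t}(\nabla u_t,\nabla u_t)\Bigr].
\end{equation}
At $t=j\tau$, the left and right limits of $\nabla u_t(x_t)$ differ by a
conditional expectation of the gradient of $f$ in its $j$-th variable. Hence
\begin{equation}\label{jump}
\sqrt{I(j\tau-)}\le\sqrt{I(j\tau+)}+\sqrt{I_*},\qquad
I((n-1)\tau-)\le I_* .
\end{equation}

The transition kernels of $x_t$ commute with conjugation. So applying $K_X$
to $u_t$ amounts to applying it, under the conditional expectation, to the
variables $x_{(j+1)\tau},\dots,x_{(n-1)\tau}$ of $f$ simultaneously. Since
$|K_X|\le2|X|$ and $|\nabla_YK_X|\le|X||Y|$, (\ref{second}) yields
\begin{equation}\label{Psi}
\EE\,\Psi(u_t)(x_t)^2\le PI_* .
\end{equation}

Let $A=Cd(1+\tau^{-1})^2\ge1$ be the bound given by (\ref{heat}) for
$\nabla^2\log p_{\ep-t}$, and let $s_0=1/(nA)$. For $t-j\tau\le s_0$ we only
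use $I'\ge-2AI$. Suppose $t-j\tau>s_0$. Given $x_\tau,\dots,x_{j\tau}$, the
density $\omega$ of $x_t$ is proportional to
$p_{t-j\tau}(xx_{j\tau}^{-1})p_{\ep-t}(x)$. So $|\nabla\log\omega|\le L$ for
some $L\le P$. Lemma~\ref{alcove}(2) with $v=|\nabla u_t|\sqrt\omega$ gives
$$
\EE[|\nabla u_t|^2;x_t\in W_r]
\le8r^2\,\EE|\nabla^2u_t|^2+4r^2(L^2+d)I(t).
$$
Take $\zeta=1/(8A(1+\ep))$, and choose $r$ with $r^{-1}\le P$ such that
$$
16Ar^2\le\zeta,\qquad 8Ar^2(L^2+d)\le\frac1{2\ep}.
$$
In (\ref{Iprime}) we use Lemma~\ref{alcove}(1) outside $W_r$, and the bound
$A$ on $W_r$. Together with (\ref{Psi}), this gives
\begin{align*}
I'&\ge\zeta\,\EE|\nabla^2u_t|^2-4\zeta AI
-2A\,\EE[|\nabla u_t|^2;x_t\in W_r]-PI_*\\
&\ge-\ep^{-1}I-PI_* .
\end{align*}
Thus $I'\ge-a(t)I-PI_*$ away from the grid, where $a\ge0$ and
$\int a\,dt\le1+2Ans_0=3$. Integrate backwards from $(n-1)\tau$, using the
factor $\exp\int_0^ta\le e^3$ and (\ref{jump}). Each of the fewer than $n$
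intervals and grid points adds at most $P\sqrt{I_*}$ to
$(I(t)\exp\int_0^ta)^{1/2}$. Hence $\sup_tI(t)\le PI_*$, and
$\Var f\le PI_*$.
\end{proof}

Let $\mu_n$ be the first non-zero eigenvalue of the elliptic form $\E$ on
$\mathcal C_n$. Since $|DF|^2\ge|\nabla F|^2/(4n)$ on $\mathcal C_n$, and since
$\bigcup_k\mathcal C_{2^kn}$ is dense in the form domain,
\begin{equation}\label{mun}
\mu_n\ge P^{-1},\qquad \mu_{2^kn}\downarrow\mu:=e_2^\la/\la
\quad(k\to\infty).
\end{equation}
We also need an estimate of Agmon type. Let
$\mathcal B_{n,r}=\{\max_{i\le n}\rho(g_i)>r\}$.

\begin{lem}\label{agmon}
Let $m$ be a multiple of $n$. Let $F$ be an eigenfunction of $\E$ on
$\mathcal C_m$, with eigenvalue at most $1$ and $\EE F^2=1$. Then
$$
\EE[F^2+\ep|DF|^2;\mathcal B_{n,r}]\le n\,2^{\,C(1+\ep)^2-r\sqrt n}.
$$
\end{lem}

\begin{proof}
Fix $i$ and put $R=\sqrt n\,\rho(g_i)$. Since $\rho$ is central,
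$|D_hR|\le\sqrt n\,\|h(\frac in)-h(\frac{i-1}n)\|\le|h|$. Let
$\chi_j=\min((R-j)_+,1)$ and $a_j=\EE[F^2;R>j]$. Testing the eigenvalue
equation with $\chi_j^2F$ gives
$$
\E(\chi_jF)\le\EE(\chi_jF)^2+\ep a_j .
$$
By Lemma~\ref{follow}(2), with $K=C(1+\ep)$,
$$
j\,\EE(\chi_jF)^2\le K\bigl(2\,\EE(\chi_jF)^2+\ep a_j\bigr).
$$
Thus $a_{j+1}\le a_j/2$ for $j\ge2K(1+\ep)$. Moreover,
$\ep\,\EE[\chi_j^2|DF|^2]\le(2+4\ep)a_j$. Summing over $i$ proves the lemma.
\end{proof}

\section{Proof of Main Theorems}

\begin{proof}[Proof of Theorem~$\ref{main1}(1)$]
By enlarging $C$ we may assume $\ep\le\ep_0$. We may also assume $\mu<1$.
Fix $G$, $y$ and $\ep$, and let $n=2^k\to\infty$. Let $F\in\mathcal C_n$ be
a normalized eigenfunction with eigenvalue $\mu_n\le1$, and put $V=DF$. Then
$\EE[D^*V|\mathcal S_n]=\mu_nF$. Up to an $\mathcal S_n$-measurable term,
$D^*V$ equals $\sum_i(V_i,b_i)$, where $V_i$ is the value of $\dot V$ on the
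$i$-th interval. Therefore
$$
\EE(D^*V)^2=\mu_n^2+\EE\sum_i\Cov(b_i|\mathcal S_n)(V_i,V_i),\qquad
\sum_i|V_i|^2=n|V|^2 .
$$
Let $\vartheta>0$. By (\ref{cov}) and Theorem~\ref{known}(1), there is $r>0$
such that, for large $n$, these covariances are at most $\vartheta\tau$
outside $\mathcal B_{n,r}$. By (\ref{heat}) they are at most $Cd$ everywhere.
Proposition~\ref{bochner} and Lemma~\ref{agmon} now give
$$
(e_0(y)-C\sqrt\ep)\mu_n\le\mu_n^2+\vartheta\mu_n+O(n^22^{-r\sqrt n}).
$$
The number $r$ and the implied constant may depend on $G$ and $\ep$, but the
last term is $o(\mu_n)$ by (\ref{mun}). Divide by $\mu_n$, let $n\to\infty$,
and then let $\vartheta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{main1}(2)$]
Let $\ep\le1$, and write $y=e^Y$ with $\|Y\|=\rho(y)\le2\pi(1-\delta)$.
Lemmas~\ref{unstable}(2) and \ref{follow}(1) with $f=1$ give
\begin{equation}\label{typical}
\EE(\kappa-1)_++\EE\rho(\gamma(t),e^{t\xi})\le C\sqrt\ep
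\qquad(0\le t\le1).
\end{equation}
Put $\xi'=\xi/\max(1,\kappa)$. Then $\|\xi'\|\le2\pi$ and
$\EE\|\xi-\xi'\|+\EE\rho(e^{\xi'},y)\le C\sqrt\ep$.

We claim that $\|\xi'-Y\|\le C_\delta\,\rho(e^{\xi'},y)$. This is clear if
$\rho(e^{\xi'},y)\ge\pi\delta$. Otherwise a $\rho$-minimizing curve from $y$
to $e^{\xi'}$ stays in $\{\rho\le2\pi-\pi\delta\}$. Now $\exp$ is a
diffeomorphism from $\{\|X\|<2\pi\}$ onto $\{\rho<2\pi\}$, and the
differential of its inverse at $e^X$ is $\ad X/(e^{\ad X}-1)$. The function
$iu/(e^{iu}-1)$ on $|u|\le2\pi-\pi\delta$ extends to an element of
$C^\infty_c(\mathbb R)$. Along the curve, the differential is therefore
$\int\psi(s)e^{s\ad X}ds$, where $\psi\in L^1(\mathbb R)$ depends only on
$\delta$. Since $e^{s\ad X}$ preserves $\|\cdot\|$, the claim follows.
Consequently
\begin{equation}\label{close}
\EE\|\xi-Y\|+\EE\rho(\gamma(t),e^{tY})\le C_\delta\sqrt\ep .
\end{equation}

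Take $h$ as in (\ref{circle}) with $([X,X'],Y)=\|Y\|$, and let $k=h-h(0)$.
By (\ref{Dbeta}) and (\ref{close}),
$$
\EE\beta(k)^2=\ep\,\EE D_k\beta(k)\le\ep\,(e_0(y)+C_\delta\sqrt\ep).
$$
The function
$$
F(\gamma)=\int_0^1\tr\bigl(\ad\ddot k(t)\,\Ad(\gamma(t)e^{-tY})\bigr)\,dt
$$
belongs to the form domain, as its Riemann sums show. Since
$\|\Ad(x)-1\|_{op}\le\rho(x)$, we have
$|DF-k|\le2\pi\int_0^1\rho(\gamma(t),e^{tY})\,dt$. As $\rho\le2\pi$,
(\ref{close}) yields
$$
\E(F)\le\ep(1+C_\delta\sqrt\ep),\qquad \EE D_kF\ge1-C_\delta\sqrt\ep .
$$
Finally, $(\ep\,\EE D_kF)^2=(\EE[F\beta(k)])^2\le\Var F\cdot\EE\beta(k)^2$.
Hence $\E(F)/\Var F\le e_0(y)+C_\delta\sqrt\ep$ when $\ep$ is small in terms
of $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{main2}$]
Let $\mathcal G$ be generated by the values of $\gamma$ on a finite set or on
an interval. Let $F$ be smooth cylindrical and $f=\EE[F|\mathcal G]$, which
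is again smooth cylindrical. Applying (\ref{ibp}) to the product of $F-f$ and
a $\mathcal G$-measurable cylindrical function, we get
\begin{equation}\label{cond}
D_hf=\EE[D_hF|\mathcal G]-\ep^{-1}\Cov(F,\beta(h)\,|\,\mathcal G)
\qquad(h\in H_0).
\end{equation}

\emph{Step 1.} We prove that $\mu\ge\Lambda^{-C}$, where
$\Lambda=d(\ep+\ep^{-1})\ge6$. We may assume $\mu<1$. Let
$n=\lceil\Lambda^K\rceil$, where $K$ is a large absolute constant. Then
$\tau$ is small, and by Theorem~\ref{main1}(1) a bridge of variance $\tau$
whose end point has $\rho\le\pi$ has normalized gap at least $\frac14$.

Let $m=2^kn$ be so large that $\mu_m\le1$, and let $F\in\mathcal C_m$ be a
normalized eigenfunction with eigenvalue $\mu_m$. Outside
$\mathcal B_{n,\pi}$, tensorization over the $n$ pieces gives
$\Var(F|\mathcal S_n)\le4\ep\,\EE[|DF|^2|\mathcal S_n]$. By Lemma~\ref{agmon},
$$
w:=\EE\Var(F|\mathcal S_n)\le4\mu_m+n\,2^{\,C(1+\ep)^2-\pi\sqrt n}.
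$$
For piecewise linear $h$, (\ref{cov}) and (\ref{heat}) give
$\Var(\beta(h)|\mathcal S_n)\le P|h|^2$. So (\ref{cond}) shows that
$f=\EE[F|\mathcal S_n]$ satisfies $\EE|\nabla f|^2\le P(\mu_m+w)$. By
Proposition~\ref{finite},
$$
1=w+\Var f\le(n\Lambda)^C\bigl(\mu_m+2^{\,C\Lambda^2-\pi\sqrt n}\bigr),
$$
where $C$ does not depend on $K$. If $K$ is large enough, the second term
contributes at most $\frac12$ for every $\Lambda\ge6$. Letting $k\to\infty$
completes Step 1.

\emph{Step 2.} We remove the dependence on large $\ep$. The diameter of $G$
is at most $2\pi\sqrt d$, so $p_1\le e^{Cd}$ by (\ref{heat}). The gap of
$-\Delta$ is at least $\frac14$, and hence $|p_{t+2}-1|\le e^{Cd-t/8}$. Thus
$\frac12\le p_t\le2$ for $t\ge t_0:=Cd\ge1$. Step 1 proves the first
assertion for $\ep\le2t_0$.

Let $\ep>2t_0$ and $n=\lfloor\ep/t_0\rfloor$, so that $t_0\le\tau\le2t_0$.
Let $F$ be smooth cylindrical and $V=DF$. After composing $F$ with some
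$\Theta_{i/n}$, we may assume that the interval $\mathcal I=[1-\frac1n,1]$
satisfies
$$
\ep\,\EE\int_{\mathcal I}|\dot V|^2dt\le\frac{\E(F)}n .
$$
Let $\mathcal G=\sigma(\gamma(t):t\le1-\frac1n)$ and $f=\EE[F|\mathcal G]$.
Step 1, applied to the last piece of the path, gives
$$
w:=\EE\Var(F|\mathcal G)\le d^C\E(F)/n .
$$
Let $h$ be a path on $[0,1-\frac1n]$ with $h(0)=0$ and $\int|\dot h|^2=1$.
Extend it linearly to $h(1)=0$. Then $|\dot h|\le n$ on $\mathcal I$, so
$$
|D_hF|\le|V|+\Bigl(n\int_{\mathcal I}|\dot V|^2dt\Bigr)^{1/2},\qquad
\Var(\beta(h)|\mathcal G)\le n^2d^C .
$$
Let $D'f$ be the gradient of $f$ on the free path space over
$[0,1-\frac1n]$. By (\ref{cond}) and $n\le\ep$,
$$
\ep\,\EE|D'f|^2\le C\E(F)+\ep^{-1}n^2d^Cw\le d^C\E(F).
$$
For the free Brownian motion, $\Var f\le\ep\,\EE|D'f|^2$. This is the
Gaussian Poincar\'e inequality for $\int\gamma^{-1}\circ d\gamma$, whose
variation in the direction $h$ is $\int\Ad(\gamma^{-1})\dot h\,dt$; see
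\cite{gross1}. On $\mathcal G$, the density of $\nu_y^\la$ with respect to
the free measure is $p_\tau(g_n)/p_\ep(y)\in[\frac14,4]$. Therefore
$$
\Var F=w+\Var f\le w+16\,\ep\,\EE|D'f|^2\le d^C\E(F).
$$
This proves the first assertion. For $y=e$ and $\la\ge C$,
Theorem~\ref{main1}(1) gives $\mu\ge\frac12$, and the second assertion
follows.
\end{proof}

\begin{proof}[Proof of Proposition~$\ref{example}$]
Here $|X|^2=2N\tr XX^*$ and $\theta(y)=i\pi\,{\rm diag}(1,0,\dots,0,-1)$.
Moreover, $\|x-x'\|_{op}\le\rho(x,x')$. By (\ref{typical}), with probability
at least $\frac12$, each of $(\kappa-1)_+$, $\rho(y,e^\xi)$ and
$\rho(\gamma(\frac12),e^{\xi/2})$ is at most $C\sqrt\ep$. We work on this
event.

The vector $\xi'=\xi/\max(1,\kappa)$ is conjugate to $\theta(e^{\xi'})$. By
Lemma~\ref{rho}(1), there are orthonormal $v,w\in\mathbb C^N$ such that
$X=i\pi(vv^*-ww^*)$ satisfies $\|\xi-X\|\le C\sqrt\ep$. Thus
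$e^X=1-2(vv^*+ww^*)$ is within $C\sqrt\ep$ of $y$ in operator norm. So $v$ and
$w$ are within $C\sqrt\ep$ of $\mathbb C^2\oplus0$. Since $\gamma(\frac12)$ is
close to $e^{X/2}$, its upper left $2\times2$ block is within $C\sqrt\ep$ of
an element of $\mathfrak{su}(2)$ with eigenvalues $\pm i$.

Let $A_1,A_2,A_3$ be a basis of this $\mathfrak{su}(2)$ which is orthonormal
for $\tr AB^*$, and put $F_j={\rm Re}\tr(A_j\gamma(\frac12))$. For small $\ep$
we have $\sum F_j^2\ge1$ on our event. The measure $\nu_y^\la$ is invariant
under conjugation by the corresponding $SU(2)$, so $\EE F_j=0$. Hence
$\sum\Var F_j\ge\frac12$, whereas $|DF_j|^2\le1/N$. This gives
$e_2^\la\le6/N$.
\end{proof}

\end{document}
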